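# Weyl's law with sharp remainder on singular semialgebraic and subanalytic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the eigenvalues of the Laplacian on a bounded subanalytic manifold of dimension $n$ whose closure may have arbitrary singularities. For Dirichlet, Neumann and all intermediate boundary conditions, we prove Weyl's law with the optimal remainder $O(\mu^{n-1})$. The estimate is uniform in subanalytic families. For semialgebraic sets in the unit ball, its constant therefore depends only on the ambient dimension and on the number and degrees of the defining polynomials.

When periodic trajectories have measure zero, we also obtain the two-term formula for all bounded subanalytic domains, and for all compact real algebraic varieties that are nonsingular in codimension one.

## 1. Introduction

In [Gr] M. Gromov studied the Laplacian on singular semialgebraic sets and bounded the number of its small eigenvalues in terms of the degree. Here we determine the eigenvalue counting function of such a set up to an error of the best possible order, again uniformly for bounded degree.

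Let $M$ be an $n$-dimensional subanalytic submanifold of the unit ball of $\mathbb R^N$. It may be the regular part of an algebraic variety, or a domain with cusps and slits. Let $\mathcal N(\mu)$ be the number of eigenvalues at most $\mu^2$. Our main result (Theorem 2.3) is
$$|\mathcal N(\mu)-c_n\operatorname{Vol}(M)\mu^n|\le C(1+\mu)^{n-1},$$
with one constant $C$ for a whole subanalytic family. The members of the family may collapse, develop thin necks or become singular.

This order of the remainder is due to Levitan, Avakumović and Hörmander for closed manifolds [H1], and to Seeley for smooth boundaries [Se]. The second term is due to Duistermaat and Guillemin [DG] and to Ivrii [I1]; see also [SV]. Coefficients and boundaries slightly better than $C^1$ are treated in [BI] and [I2]. Ivrii's rescaling method also covers Dirichlet problems with spikes and cuts, given a suitable scaling function [I3, §3.1]. For Riesz means on Lipschitz domains see [FL].

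The Neumann problem is more sensitive to singularities. On $C^{0,\alpha}$ domains, Netrusov and Safarov obtained the remainder $O(\mu^{(n-1)/\alpha})$ and showed that it is optimal in that class [NS]. We know of no published sharp estimate for general singular algebraic varieties, or for the Neumann problem on general semialgebraic domains. Nor do we know one that is uniform over the smooth varieties of a given degree.

Throughout, "subanalytic" means globally subanalytic, which includes semialgebraic. We assume $n\ge2$, the case of curves being elementary.

Section 2 contains the statements. In Section 3 we cut a subanalytic set into boundedly many pieces that satisfy a uniform Poincaré inequality. In Section 4 we deduce the main theorems from this and two further results. The first, proved in Section 5, covers the pieces of $M$ by cubes and half-cubes in which the metric is Lipschitz and whose sizes satisfy $\sum r_i^{n-1}\le C$. The second, proved in Section 6, is a sharp local Weyl law in such a chart.

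## 2. The Main Results

**Notations 2.1.** We write $c_n$ for $(2\pi)^{-n}$ times the volume of the unit ball of $\mathbb R^n$. A **family** consists of the fibres of a subanalytic set or function over a parameter $p$.

Subanalytic constructions are always carried out with the parameter, which we usually omit. The number of pieces, the constants $C,c>0$, and the constants implicit in $O(\cdot)$ and $\approx$ are then independent of $p$.

We use analytic cell decomposition and definable choice [DM], and the following covering bound [YC].

> **(2.1)** The members of a family of sets of dimension at most $k$ in a fixed ball can be covered by $Cs^{-k}$ balls of radius $s$, for $0<s\le1$. In particular, their $k$-volumes are bounded.

**Definitions 2.2.** Let $M\subset\mathbb R^N$ be a $C^1$ submanifold, not necessarily closed or connected, with the induced metric. The space $H^1(M)$ consists of the functions $u$ with $u,|\nabla u|\in L^2(M)$, and $H^1_0(M)$ is the closure of the compactly supported ones.

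A **boundary condition** is a closed subspace $\mathcal V$ with $H_0^1(M)\subset\mathcal V\subset H^1(M)$. The two extreme cases are the **Dirichlet** and **Neumann** conditions. The form $\int|\nabla u|^2$ on $\mathcal V$ defines a self-adjoint operator $H\ge0$.

When its spectrum is discrete, $(u_j)$ denotes a real orthonormal eigenbasis, with $Hu_j=\mu_j^2u_j$ and $\mu_j\ge0$. We write $E_\mu$ for the projection onto the span of the $u_j$ with $\mu_j\le\mu$, and $\mathcal N(\mu)=\operatorname{tr}E_\mu$.

**Theorem 2.3 (Sharp Weyl law).** *Let $(M_p)$ be a subanalytic family of $n$-dimensional $C^1$ submanifolds of the unit ball of $\mathbb R^N$. There is a constant $C$ such that, for every $p$ and every boundary condition, the spectrum is discrete and*
$$|\mathcal N(\mu)-c_n\operatorname{Vol}(M_p)\mu^n|\le C(1+\mu)^{n-1}\qquad(\mu\ge0).$$

**Remark 2.4.** The round sphere shows that the exponent is optimal. The semialgebraic manifolds defined by a given number of polynomials of a given degree form one family. So do the regular parts of the complex projective varieties of given dimension and degree in $\mathbb P^k$, since the Fubini–Study metric is induced by a real algebraic embedding. We do not estimate how $C$ grows with the degree.

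**Definition 2.5.** A bounded subanalytic manifold $M$ is **regular in codimension one** if there is a compact subanalytic set $Z$, of dimension at most $n-2$, with the following property. The set $M\setminus Z$ is the interior of a $C^\infty$ manifold with boundary $\widehat M$, and the inclusion extends to a proper $C^\infty$ immersion $\widehat M\to\mathbb R^N\setminus Z$.

Every bounded open subanalytic subset of $\mathbb R^n$ has this property; a slit then appears twice in $\partial\widehat M$. So does the regular part of a compact variety whose singular locus has codimension at least two, with $\partial\widehat M=\emptyset$.

**Theorem 2.6 (Second term).** *Let $M$ be regular in codimension one. Suppose that the periodic billiard trajectories of $\widehat M$, including closed geodesics, have measure zero. Then*
$$\mathcal N(\mu)=c_n\operatorname{Vol}(M)\mu^n\pm\tfrac14c_{n-1}\operatorname{Vol}_{n-1}(\partial\widehat M)\mu^{n-1}+o(\mu^{n-1}),$$
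*with $+$ for the Neumann condition and $-$ for the Dirichlet condition.*

## 3. Poincaré Inequality

We use the preparation theorem of Parusiński and Lion–Rolin ([Pa], [LR]), in the form stated in [CM, §2].

**Theorem 3.1.** *Let finitely many subanalytic functions $f(x,y)$ be given on a subanalytic subset of $\mathbb R^k\times\mathbb R$. This set has a finite partition into graphs and bands of analytic subanalytic functions of $x$, such that on each band*
$$f=a(x)\,t^q\,U\big(a_1(x)t^{q_1},\dots,a_l(x)t^{q_l}\big),\qquad t=|y-\theta(x)|.$$
*The exponents are rational, and $\theta,a,a_i$ are analytic and subanalytic. The centre $\theta$ is the same for all $f$, and its graph misses the band. The arguments of $U$ are bounded, and $U$ is analytic and positive near the closure of their range.*

**Definition 3.2.** A **monomial** is a function $a(p)s^\alpha$ of $s\in(0,1)^n$, with $a$ subanalytic and $\alpha\in\mathbb Q^n$. A **monomial domain** is a set of pairs $(p,s)$ given by a subanalytic condition on $p$ and finitely many inequalities $m<1$, with $m$ a monomial.

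A **unit** on it is a function $U(m_1,\dots,m_k)$ of bounded monomials, with $U$ analytic and positive near the closure of their range. A function is **prepared** if it is a monomial times a unit.

The next lemma is a variant of the iterated preparation in [CM]. Its induction uses the affine fibre coordinate on each band and passes the widths and coefficients down to the base, as in [ShV, §5].

**Lemma 3.3.** *Let $(A_p)$ be a family of bounded subsets of $\mathbb R^n$, carrying finitely many subanalytic functions $f$. There are finitely many monomial domains $S$, with analytic open embeddings $\Phi_p:S_p\to A_p$, such that:*

1. *the images are disjoint and cover $A_p$ up to a null set;*
2. *the functions $f\circ\Phi$ and $\det d\Phi_p$ are prepared.*

*Proof.* The case $n=0$ is trivial. For the inductive step, apply Theorem 3.1 in the last variable and discard the graphs. After splitting its base, a band is given by
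$$y=\theta\pm t,\qquad t_0<t<t_0+w,$$
where $w>0$ and either $t_0\equiv0$ or $t_0>0$. Apply the induction hypothesis to the base and to the functions $a,a_i,t_0,w$. Put $t=t_0+s_nw$ with $0<s_n<1$. The Jacobian is multiplied by $\pm w$, so it is prepared.

If $t_0\equiv0$, then $t$ is prepared. Otherwise write $t_0=m_0v_0$ and $w=m_1v_1$, with positive monomials $m_i$ and units $v_i$. On the monomial domains $\{s_nm_1<m_0\}$ and $\{s_nm_1>m_0\}$ we have, respectively,
$$t=m_0\Big(v_0+\frac{s_nm_1}{m_0}v_1\Big),\qquad t=s_nm_1\Big(v_1+\frac{m_0}{s_nm_1}v_0\Big).$$
So $t$ is prepared on both.

It follows that $at^q$ and the $a_it^{q_i}$ are prepared. The latter are bounded, so they are analytic functions of bounded monomials. Substituting them into $U$ gives a unit. ∎

**Proposition 3.4.** *Let $(A_p)$ be a family of bounded subsets of $\mathbb R^n$. Up to a null set, each $A_p$ is the disjoint union of at most $C$ open subsets $A'$ satisfying*
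$$\inf_{a\in\mathbb R}\int_{A'}|u-a|^2\le C(\operatorname{diam}A_p)^2\int_{A'}|\nabla u|^2\qquad(u\in H^1(A')).$$

*Proof.* By translating and dilating, we reduce to sets of diameter $1$ in a fixed ball. Apply Lemma 3.3 to the coordinate functions, and let $A'=\Phi_p(S_p)$.

In the variables $\xi_i=\log s_i$, the set $S_p$ is convex. Lebesgue measure on $A'$ pulls back to a measure comparable to $e^{\ell(\xi)}d\xi$, with $\ell$ affine. Moreover, for finitely many bounded monomials $m_i$,
$$|d\Phi_p(\dot\xi)|\le C\sum_i|dm_i(\dot\xi)|.$$

We may assume that $u$ is smooth. Put $v=u\circ\Phi_p$ and $G=|\nabla u|\circ\Phi_p$. By exhaustion, it suffices to prove
$$\int_\Omega(v-a)^2e^\ell\le C_1\int_\Omega G^2e^\ell \tag{3.1}$$
for convex open $\Omega\Subset S_p$, where $a$ is chosen so that $\int_\Omega(v-a)e^\ell=0$.

We use the localization lemma [KLS, §2], which goes back to [PW]. It says that if $h_1,h_2$ are continuous on $\overline\Omega$, with $\int h_1>0$ and $\int h_2=0$, then the same two relations hold on some segment $\xi(\tau)$, $0\le\tau\le1$, in $\overline\Omega$. The weight on the segment is the $(n-1)$st power of a nonnegative affine function. It is therefore enough to prove (3.1) on a segment with a log-concave weight $\omega(\tau)$, where $a$ is the weighted mean.

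Set $\gamma(\tau)=1+\sum_i|(m_i\circ\xi)'(\tau)|$. This is a sum of exponentials, hence log-convex. Each $m_i\circ\xi$ is bounded and monotone, so $L=\int_0^1\gamma\le C$.

In the variable $r=\int_0^\tau\gamma$ we have $|v_r|\le CG$, and the weight becomes $h=\omega/\gamma$. It is log-concave in $\tau$, so it increases up to some point $r_0$ and then decreases. By Cauchy–Schwarz,
$$|v(r)-v(r_0)|^2h(r)\le L\int_0^L|v_r|^2h.$$
Integrate in $r$. Since the mean minimizes the quadratic deviation, (3.1) follows. ∎

## 4. Weyl's Law

### 4.1. Patches

Let $Q=(-1,1)^n$ and $Q^+=Q\cap\{x_n>0\}$, and let $\sigma$ be the reflection $x_n\mapsto-x_n$. A **$\Lambda$-metric** is a metric whose matrix is $\Lambda$-Lipschitz and has eigenvalues in $[\Lambda^{-1},\Lambda]$.

**Definition 4.1.** Let $(D,g)$ be a Riemannian manifold. A function $\psi:D\to[0,1]$ is a **$\Lambda$-patch of size $r$** if there is a diffeomorphism $\kappa$ from $Q$ or $Q^+$ onto an open subset of $D$ such that:

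1. $r^{-2}\kappa^*g$ is a $\Lambda$-metric;
2. $\psi\circ\kappa$ is $\Lambda$-Lipschitz, and $\psi$ vanishes outside the image of $\frac12Q$ or $\frac12Q^+$;
3. in the case of $Q^+$, the metric extends to a $\sigma$-invariant $\Lambda$-metric on $Q$, and $\kappa(Q^+\cap s\overline Q)$ is closed in $D$ for all $s<1$.

The last requirement says that the face $x_n=0$ lies on the frontier of $D$.

**Theorem 4.2 (Local Weyl law).** *Let $H$ be the Laplacian on $D$ with Dirichlet, Neumann or mixed conditions, and suppose that its spectrum is discrete. Let $\psi$ be a $\Lambda$-patch of size $r$. In the case of $Q^+$, suppose that only one of the two conditions is imposed on the face $x_n=0$. Then*
$$\Big|\operatorname{tr}(\psi E_\mu)-c_n\mu^n\int_D\psi\Big|\le C(n,\Lambda)(1+r\mu)^{n-1}.$$

The proof is in Section 6. The next theorem, proved in Section 5, supplies the patches.

**Theorem 4.3 (Covering theorem).** *Let $\varphi:D\to\mathbb R^{N-n}$ be a family of analytic maps on open subsets of the unit ball of $\mathbb R^n$, with $|d\varphi|\le C$. Give $D$ the metric $g$ of the graph of $\varphi$. After removing a closed nowhere dense subanalytic set from $D$, and writing $\delta=\operatorname{dist}(\cdot,\partial D)$, we have:*

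1. *$|\partial g|\le C/\delta$;*
2. *there are $C$-patches $\psi_i$ of sizes $r_i$, supported in $\{\delta\le Cr_i\}$, with*
$$\sum_i\psi_i=1,\qquad\sum_ir_i^{n-1}\le C.$$

We also need the usual Tauberian estimate. Fix an even Schwartz function $\rho\ge0$ that is positive on $[-1,1]$, with $\int\rho=1$ and $\operatorname{supp}\hat\rho\subset(-1,1)$. Put $\rho_\tau(s)=\tau\rho(\tau s)$. For a bounded operator $B$, set
$$\nu_B=\sum_j\langle Bu_j,u_j\rangle(\delta_{\mu_j}+\delta_{-\mu_j}),$$
so that $\nu_B([-\mu,\mu])=2\operatorname{tr}(BE_\mu)$.

**Lemma 4.4.** *If $\nu$ is a positive measure and $\rho_\tau*\nu(s)\le a(b+|s|)^{n-1}$ for all $s$, then*
$$\Big|\nu([-\mu,\mu])-\int_{-\mu}^\mu\rho_\tau*\nu\Big|\le C_n\,a\tau^{-1}(b+\tau^{-1}+\mu)^{n-1}.$$

*Proof.* The interval of length $1/\tau$ centred at $s$ has mass at most $Ca\tau^{-1}(b+|s|)^{n-1}$. The function $1_{[-\mu,\mu]}-\rho_\tau*1_{[-\mu,\mu]}$ is $O\big((1+\tau\,||s|-\mu|)^{-n-1}\big)$. Sum over consecutive intervals. ∎

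### 4.2. Proof of the sharp Weyl law

*Proof of Theorem 2.3.*

**STEP 1: Reduction to graphs.** Each tangent space of $M$ projects onto some coordinate $n$-plane with uniformly bounded inverse. By cell decomposition, $M$ is therefore, up to a null set, a disjoint union of boundedly many graphs as in Theorem 4.3. These graphs are open in $M$.

By the min-max principle, $\mathcal N$ lies between the sum of their Dirichlet counting functions and the sum of their Neumann counting functions. So it suffices to treat one $(D,g)$ satisfying the conclusions of Theorem 4.3, with either condition.

The metric $g$ is uniformly comparable to the Euclidean metric, so Proposition 3.4 applies to it. Applying that proposition to the intersections of $D$ with the cubes of arbitrarily fine grids shows that the spectrum is discrete. By monotonicity we may assume $\mu\ge1$.

**STEP 2: The large patches.** By Theorems 4.2 and 4.3, the patches with $r_i\ge1/\mu$ contribute their share of $c_n\operatorname{Vol}(D)\mu^n$, with total error at most
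$$C\sum_i(r_i\mu)^{n-1}\le C\mu^{n-1}.$$
The share of the remaining patches is at most $C\mu^n\sum_{r_i<1/\mu}r_i^n\le C\mu^{n-1}$. They are supported in $D_s=\{\delta<s\}$, where $s=C/\mu$. With $e=\sum_{\mu_j\le\mu}u_j^2$, it remains to prove
$$\int_{D_s}e\le C\mu^{n-1}. \tag{4.1}$$

**STEP 3: The layer $D_s$.** By (2.1), the shell $D_{2s}\setminus D_s$ is covered by $O(\mu^{n-1})$ cubes of side $cs$. By part 1 of Theorem 4.3, each of them carries a patch of size $\approx s$ that equals $1$ on it. Theorem 4.2 then gives
$$\int_{D_{2s}\setminus D_s}e\le C\mu^{n-1}. \tag{4.2}$$

Let $\zeta$ be a function of $\delta$ that equals $1$ on $D_s$, vanishes outside $D_{2s}$, and has $|\nabla\zeta|\le C\mu$. Testing the eigenvalue equation against $\zeta^2u_j$ gives
$$\int_{D_s}|\nabla u_j|^2\le C\mu^2\int_{D_{2s}}u_j^2\qquad(\mu_j\le\mu).$$

Cut $D_s$ by a grid of mesh $\eta/\mu$, and apply Proposition 3.4 with $s$ and the cube as extra parameters. By (2.1), this produces at most $C_\eta\mu^{n-1}$ pieces $A'$. On each of them,
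$$\int_{A'}u_j^2\le\frac{\langle u_j,1_{A'}\rangle^2}{\operatorname{Vol}(A')}+\frac{C\eta^2}{\mu^2}\int_{A'}|\nabla u_j|^2,$$
with $C$ independent of $\eta$. Sum over $j$, using Bessel's inequality, and then over $A'$:
$$\int_{D_s}e\le C_\eta\mu^{n-1}+C\eta^2\int_{D_{2s}}e.$$
Fix $\eta$ with $C\eta^2\le\frac12$. Then (4.1) follows from (4.2). ∎

### 4.3. The second term

Let $K$ be a compact smooth Riemannian manifold with corners, whose faces meet two at a time along a set $\Sigma$ of codimension two. Impose the Dirichlet or the Neumann condition on each face, and put
$$W_\psi(\mu)=c_n\mu^n\int_K\psi+\tfrac14c_{n-1}\mu^{n-1}\Big(\int_{\partial_{\rm Neu}K}\psi-\int_{\partial_{\rm Dir}K}\psi\Big).$$

Call a billiard trajectory *regular* if it avoids $\Sigma$ and its reflections are transversal and locally finite in time. Almost every trajectory is regular for all time. Let $T\in(0,\infty]$ denote the least period, as a function on $S^*K$.

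The next lemma is classical when $\Sigma=\emptyset$ ([H2, §29.3], [SV, §1.7]). We follow the usual proof and use Theorem 4.2 at the corners.

**Lemma 4.5.** $\displaystyle\limsup_{\mu\to\infty}\mu^{1-n}|\mathcal N(\mu)-W_1(\mu)|\le C_n\int_{S^*K}T^{-1}.$

*Proof.* Let $\psi:K\to[0,1]$ be the square of a smooth function. Choose it to vanish within distance $\varepsilon$ of $\Sigma$, to equal $1$ beyond distance $2\varepsilon$, and to satisfy $|\nabla\psi|\le C/\varepsilon$.

Using Fermi coordinates at the faces, write $1-\psi$ as a sum of patches with sizes comparable to their distances from $\Sigma$. Then $\sum r_i^{n-1}\le C_K\varepsilon$. The patches of size less than $1/\mu$ occupy volume $O(\mu^{-2})$, and $e\le C_K\mu^n$ by the heat kernel bound on a Lipschitz domain. Hence
$$\operatorname{tr}((1-\psi)E_\mu)=W_{1-\psi}(\mu)+O_K(\varepsilon\mu^{n-1}+\mu^{n-2}).$$
So it suffices to prove the stated bound for $\operatorname{tr}(\psi E_\mu)-W_\psi(\mu)$.

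Say that an operator $B$ with principal symbol $b$ is *good up to time $\tau$* if
$$\phi*\nu_B(\mu)=(2\pi)^{-n}\mu^{n-1}\int_{S^*K}b\int_{\mathbb R}\phi+o(\mu^{n-1})$$
whenever $\hat\phi\in C_c^\infty(-\tau,\tau)$. We use three standard facts about the wave trace ([DG], [I1], [H2, §§24.2, 29.1, 29.3], [SV]). By finite propagation speed they apply away from $\Sigma$.

* **(a)** There is $\tau_0>0$ such that every smooth function supported in $\operatorname{supp}\psi$ is good up to time $\tau_0$. Moreover, $\frac12\int_{-\mu}^\mu\rho_\tau*\nu_\psi=W_\psi(\mu)+o(\mu^{n-1})$ for $\tau\le\tau_0$.
* **(b)** Classical pseudodifferential operators of order $0$, supported in a given compact subset of the interior, are good up to a time $\tau_1>0$ depending only on that subset.
* **(c)** Such an operator is good up to time $\tau$ if every trajectory from its microsupport is regular and does not close up for $|t|\le\tau$.

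Suppose that $B\ge0$ is good up to time $\tau$, and let $\tau'\le\tau$. Then
$$\limsup\mu^{1-n}\Big|\nu_B([-\mu,\mu])-\int_{-\mu}^\mu\rho_{\tau'}*\nu_B\Big|\le C_n\tau^{-1}\int b. \tag{4.3}$$
For $\tau'=\tau$ this is Lemma 4.4. Replacing $\tau$ by $\tau'$ changes the integral by $o(\mu^{n-1})$, as one sees by taking for $\phi$ the odd primitive of $\rho_\tau-\rho_{\tau'}$.

Given $\beta>0$, choose an interior cutoff $0\le\zeta\le1$ with $\tau_0^{-1}\int\psi(1-\zeta^2)<\beta$. Let $\tau_1$ be the time in (b) for a neighbourhood of $\operatorname{supp}\zeta$.

The condition in (c) is open. Approximate from inside, by compact sets of regular covectors, finitely many of the sets $\{2^k<T\le2^{k+1}\}$ and one set $\{T>2^L\}$ with $L$ large. A partition of unity then gives smooth symbols $a_0,\dots,a_l$ with $\sum a_k^2=\psi\zeta^2$. For $k\ge1$, the support of $a_k$ satisfies (c) for some time $t_k$, and
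$$\tau_1^{-1}\int a_0^2+\sum_{k\ge1}t_k^{-1}\int a_k^2\le2\int T^{-1}+\beta.$$

Quantizing these symbols, we obtain
$$\psi=\psi(1-\zeta^2)+\sum_k A_k^*A_k+R,$$
where $R$ has order $-1$ and is supported in the interior. Interior elliptic estimates give $|\langle Ru_j,u_j\rangle|\le C(1+\mu_j)^{-1}\int\zeta_1u_j^2$ for another interior cutoff $\zeta_1$. So the left side of (4.3) vanishes for $B=R$.

Add the estimates (4.3) for the other terms, with one small $\tau'$. Then use (a) and let $\beta\to0$. ∎

*Proof of Theorem 2.6.* We may assume $Z\ne\emptyset$. A continuous subanalytic function on an open set can be approximated by a $C^\infty$ subanalytic function, within any positive continuous subanalytic error [VV]. So there is such a function $h$ on $\mathbb R^N\setminus Z$ with $h\approx\operatorname{dist}(\cdot,Z)$. Put $h=0$ on $Z$.

By Sard's theorem, for almost every $\eta>0$ the set $K_\eta=\{h\ge\eta\}\subset\widehat M$ is a compact manifold with corners. Cut $M$ along the new face $\{h=\eta\}$. Imposing the Dirichlet condition there gives a lower bound for $\mathcal N$, and imposing the Neumann condition gives an upper bound.

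By (2.1), the set $M\cap\{h\le\eta\}$ meets $O(\eta^{2-n})$ cubes of a grid of mesh $\eta$. Rescale these cubes to unit size. By (2.1) again, the new face has area $O(\eta)$. By Theorem 2.3 and bracketing, the Weyl remainder of $M\cap\{h<\eta\}$, with any boundary condition, is at most
$$C\eta^{2-n}(1+\eta\mu)^{n-1}\le C\eta\mu^{n-1}\qquad(\mu\ge1/\eta).$$

The periodic trajectories of $K_\eta$ that miss the new face have measure zero by hypothesis. On the others, Liouville measure is the flux measure of the new face times $dt$, where $t$ runs until the next visit to that face. This time is at most $T$. Hence $\int T^{-1}$ is at most the total flux, which is $O(\eta)$.

Apply Lemma 4.5 to $K_\eta$ and let $\eta\to0$. The area of $\partial\widehat M\cap K_\eta$ tends to that of $\partial\widehat M$. The latter is finite, because $\partial\widehat M$ maps with bounded multiplicity to a bounded subanalytic set of dimension at most $n-1$. ∎

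## 5. Lipschitz Charts

In this section we prove Theorem 4.3. We begin with two derivative estimates. The first is known; compare [Pa] and [NV].

**Lemma 5.1.** *Let $h$ be a subanalytic function on $\mathbb R^k$. There is a closed nowhere dense subanalytic set $Y$ outside which $h$ is analytic and*
$$|\partial_ih|\le C|h|/\delta_i.$$
*Here $\delta_i$ is the distance to $Y$ along the line in the $i$th coordinate direction. In particular, $|\nabla h|\le C|h|/\operatorname{dist}(\cdot,Y)$.*

*Proof.* Apply Theorem 3.1 in each variable, and let $Y$ be the union of the boundaries of all the pieces. On a band, the prepared form gives $|t\partial_th|\le C|h|$. The centre lies outside the band, so $t\ge\delta_i$. ∎

The second estimate bounds tangential derivatives uniformly up to the edge of a band.

**Lemma 5.2.** *Let $h$ be a $C^1$ subanalytic function on an open set $\{x\in B,\ 0<t<w(x)\}$, with $B\subset\mathbb R^{n-1}$. Suppose that $|h|+|t\partial_th|\le a(x)$, with $a$ subanalytic. Then there is a closed nowhere dense subanalytic set $Y'\subset\mathbb R^{n-1}$ such that*
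$$|\partial_xh(x,t)|\le Ca(x)/\operatorname{dist}(x,Y').$$

*Proof.* Fix $j<n$ and put $S(x)=\sup_t|\partial_jh(x,t)|$. For $0<L<\infty$, definable choice gives a section $\tau=\tau_L(x)$ on which $|\partial_jh|\ge\min(L,S/2)$. Wherever $\tau$ is differentiable,
$$(\partial_jh)(x,\tau)=\partial_j\big[h(x,\tau(x))\big]-(t\partial_th)(x,\tau)\,\frac{\partial_j\tau}{\tau}.$$
Apply Lemma 5.1 to $h(x,\tau(x))$ and to $\tau$, with $L$ as an extra parameter. We obtain
$$\min(L,S(x)/2)\le Ca(x)/\operatorname{dist}(x,Y_L),$$
with $C$ independent of $L$.

Suppose that $S=\infty$ on some ball. Shrinking the ball, we may assume that $a$ is bounded on it. By (2.1), it contains points whose distance from $Y_L$ is bounded below independently of $L$. For large $L$ this is a contradiction.

Thus $S$ is finite outside a nowhere dense set. Repeat the argument there with a section on which $|\partial_jh|\ge S/2$. ∎

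### 5.1. Proof of the covering theorem

**STEP I: Preparation of the frontier.**

Apply Lemma 5.1 to the first and second derivatives of $\varphi$, extended by zero, and remove the exceptional sets from $D$. Let $Y$ be the frontier of the new $D$. Then
$$|\partial_i^k\,d\varphi|\le C\delta_i^{-k}\qquad(k=0,1,2). \tag{5.1}$$
This proves part 1 of the theorem.

Up to a set of dimension at most $n-2$, the set $Y$ is a disjoint union of boundedly many analytic graphs
$$\Gamma=\{(x,f(x)):x\in B\},\qquad|\nabla f|\le C.$$
Each $B$ is open in some coordinate hyperplane. Let $w^\pm(x)\ge0$ be the largest number such that $(x,f(x)\pm t)\in D$ for $0<t<w^\pm(x)$.

We may remove closed nowhere dense sets from $B$ and pass to connected components. Write $d(x)=\operatorname{dist}(x,\partial B)$. By Lemma 5.1 we may then assume that $w^\pm$ are analytic and
$$|\nabla w^\pm|\le Cw^\pm/d,\qquad|\partial^\alpha f|\le Cd^{1-|\alpha|}\quad(1\le|\alpha|\le3).$$
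In particular, each of $w^\pm$ is either positive or identically zero. A **face** is a graph together with a side on which this width is positive. We describe the construction for the upper side, and write $w=w^+$.

Put $h(x,t)=d\varphi(x,f(x)+t)$ for $0<t<w(x)/2$. On this set the vertical distance to $Y$ equals $t$. So (5.1) bounds $h$, $t\partial_th$ and $(t\partial_t)^2h$.

Apply Lemma 5.2 first to $h$ and $t\partial_th$, and then to $\partial_xh$. After shrinking $B$ again, the parametrization
$$F(x,t)=\big(x,\ f(x)+t,\ \varphi(x,f(x)+t)\big)$$
satisfies
$$|\partial_x^\alpha\,dF|\le Cd^{-|\alpha|}\quad(|\alpha|\le2),\qquad|t\partial_t\,dF|\le C. \tag{5.2}$$

Let $Z$ be the closure of the union of $Y\setminus\bigcup\Gamma$ and all the sets $\overline\Gamma\setminus\Gamma$. Then $\dim Z\le n-2$. Lifting to $\Gamma$ a shortest segment from $x$ to $\partial B$ gives
$$\operatorname{dist}\big((x,f(x)),Z\big)\le Cd(x). \tag{5.3}$$

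**STEP II: Charts at a face.**

Set $r=\min(d,w)$. Where $w\le d$ we have $|\nabla w|\le C$. So $r$, extended by zero outside $B$, is $C$-Lipschitz.

Fix $x_0\in B$. For a small constant $c_0$, the box
$$|x-x_0|<c_0r(x_0),\qquad0<t<c_0r(x_0) \tag{5.4}$$
lies in $\{t<w/2\}$, and $r\approx r(x_0)$ on it. Rescale it to $\{|x|<1,\ 0<t<1\}$, and rescale the metric accordingly.

The metric is uniformly elliptic in these coordinates, but it need not be Lipschitz in $t$. To correct this, complete the square:
$$g=\sum_{i,j<n}\gamma_{ij}\theta^i\theta^j+(\theta^n)^2,\qquad\theta^i=dx^i+b^i\,dt,\quad\theta^n=b^n\,dt.$$
Here $\gamma_{ij}=\langle\partial_iF,\partial_jF\rangle$ and $b^n\ge c$. By (5.2), the vector $b=(b^1,\dots,b^n)$ satisfies
$$|b|+|\partial_xb|+|\partial_x^2b|+|t\partial_tb|\le C.$$
The matrix $\gamma$ is Lipschitz in all variables, because $\partial_t\partial_iF=\partial_i\partial_tF$ is bounded by (5.2).

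Define new coordinates by
$$X(x,t)=(x,0)+\int_0^tb(x,s)\,ds.$$
Extend $b$ by the last basis vector for $t\notin(0,1)$. The map $X_0=(x,0)+\int_0^tb(0,s)\,ds$ is a uniformly bi-Lipschitz homeomorphism of $\mathbb R^n$. On the ball of radius $\eta$, the difference $X-X_0$ is $C\eta$-Lipschitz.

For a fixed small $\eta$, the map $X$ is therefore bi-Lipschitz on this ball, and its image contains a cube of fixed size about the origin. Also, $X^n$ has the sign of $t$.

For $t>0$ we have
$$dX=\theta+\Big(\int_0^t\partial_xb\,ds\Big)dx,\qquad dx^j=\theta^j-\frac{b^j}{b^n}\theta^n.$$
The integral is Lipschitz and $O(t)$. The ratios $b^j/b^n$ are bounded and have gradient $O(1/t)$. Hence $dX=(I+A)\theta$, where $A$ is Lipschitz and $|A|\le Ct$. In the coordinates $X$, the matrix of $g$ is
$$(I+A)^{-\mathsf T}\begin{pmatrix}\gamma&0\\0&1\end{pmatrix}(I+A)^{-1}.$$
This matrix is Lipschitz, and its mixed entries vanish at $X^n=0$. So it extends to a $\sigma$-invariant Lipschitz metric.

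Since $\{t=0\}$ lies in $Y$, the map $X^{-1}$ gives a half-cube chart as in Definition 4.1, of size $\approx r(x_0)$.

**STEP III: The partition of unity.**

For a small constant $\varepsilon$, the **collar** of the face is
$$\{(x,f(x)+t):x\in B,\ 0<t\le\varepsilon r(x)\}.$$
It is closed in $D$.

Let $q$ be a point of the collar over $x_0$. Then $\delta(q)\le\varepsilon r(x_0)$. The open ball of radius $\delta(q)$ about $q$ misses $\Gamma$, so its closure lies in the union of $\Gamma$ and the box (5.4). That box is contained in $D$. Hence all the points of $Y$ nearest to $q$ lie on $\Gamma$. The graphs are disjoint, so the collars of different faces are disjoint.

Let $\chi:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For each face, put $\chi_\Gamma=\chi\big(t/(\varepsilon r(x))\big)$ on its collar and $\chi_\Gamma=0$ elsewhere. Then $|\nabla\chi_\Gamma|\le C/r\le C/\delta$. Set $\chi_0=1-\sum\chi_\Gamma$, where the sum is over all faces.

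Since $r$ is Lipschitz, $B$ has a Whitney partition of unity $(\beta_a)$ with $|\nabla\beta_a|\le C/r(x_a)$. It is subordinate to balls $B(x_a,\varepsilon r(x_a))$ of bounded overlap. By Step II, for small $\varepsilon$ the functions $\beta_a\chi_\Gamma$ are patches of sizes $\approx r(x_a)$. Moreover,
$$\sum_ar(x_a)^{n-1}\le C\operatorname{Vol}_{n-1}(B)\le C. \tag{5.5}$$

Now multiply $\chi_0$ by a Whitney partition of unity of $D$. By part 1 of the theorem, the nonzero products are patches with full cubes as charts, and their sizes are comparable to $\delta$. Together with the boundary patches they sum to $1$. It remains to estimate their sizes.

**STEP IV: Summation of the interior patches.**

Each interior patch contains a point $q$ with $\chi_0(q)\ne0$. Put $\delta=\delta(q)$, and let $y$ be a point of $Y$ nearest to $q$.

**Claim.** For a large constant $C_2$, either $\operatorname{dist}(y,Z)\le C_2\delta$, or $y=(x,f(x))$ lies on a face with $r(x)\approx\delta$.

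Suppose that the first alternative fails. Then $y$ lies on some $\Gamma$, and (5.3) gives $d(x)\ge C_2\delta/C>2\delta$. The ball $B(q,\delta)\subset D$ is tangent to $\Gamma$ at $y$. Since $|\nabla f|\le C$, the vertical line through $y$ meets this ball in a chord of length at least $c\delta$ ending at $y$. So the side containing the ball is a face, and $r(x)\ge c\delta$.

Write $q=(x_1,f(x_1)+t)$, where $|x_1-x|\le\delta$ and $0<t\le C\delta$. Since $\chi_0(q)\ne0$, we have $t>\varepsilon r(x_1)/2$. Hence $r(x)\le r(x_1)+C\delta\le C\delta$, which proves the claim.

By (2.1), at most $C2^{k(n-2)}$ Whitney cubes of size $\approx2^{-k}$ satisfy the first alternative. Their total contribution to $\sum r_i^{n-1}$ is at most $C\sum_{k\ge0}2^{-k}$.

A cube satisfying the second alternative is within distance $C\delta$ of a boundary patch of size $\approx\delta$. Each boundary patch arises in this way from boundedly many Whitney cubes. So (5.5) bounds their contribution as well. ∎

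## 6. Proof of the Local Weyl Law via Commutators

We first work on the torus $\mathbb T=\mathbb R^n/4\mathbb Z^n$. The argument combines Rellich's identity with a commutator sum rule of the kind used by Harrell and Stubbe [HS]. In this section, constants depend only on $n$ and $\Lambda$.

**Proposition 6.1.** *Let $H$ be the Laplacian of a $\Lambda$-metric $g$ on $\mathbb T$, and let $\psi$ be a real $\Lambda$-Lipschitz function supported in $Q$. For $\mu\ge1$,*
$$\operatorname{tr}(\psi E_\mu)=c_n\mu^n\int\psi+O(\mu^{n-1}).$$
*If $g$ and $\psi$ are $\sigma$-invariant, then also $\operatorname{tr}(\sigma\psi E_\mu)=O(\mu^{n-1})$.*

*Proof.* Comparison with the flat metric gives $\mathcal N(\mu)\le C\mu^n$. By elliptic regularity, the eigenfunctions have two derivatives in $L^2$. Write $E=E_\mu$, and let $\|\cdot\|_2$ denote the Hilbert–Schmidt norm.

**STEP 1: Matrix elements of a vector field.** Let $A$ be a vector field with Lipschitz norm at most $C$. Integration by parts gives Rellich's identity
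$$\langle Au,Hv\rangle+\langle Hu,Av\rangle=\int b(\nabla u,\nabla v),$$
where $b$ is a bounded tensor. Since $A^*=-A-\operatorname{div}A$, it follows that
$$(\mu_k^2-\mu_j^2)\langle Au_j,u_k\rangle=\int b(\nabla u_j,\nabla u_k)+\mu_j^2\langle(\operatorname{div}A)u_j,u_k\rangle.$$

Let $\mu_j\le\mu<\mu_k$ and divide by $\mu_k+\mu_j$. Apply Bessel's inequality to the orthonormal systems $(\nabla u_k/\mu_k)$ and $(u_k)$. Together with $\|Au_j\|\le C\mu$, this gives
$$\sum_{\mu_k>\mu}\big(1+(\mu_k-\mu_j)^2\big)\langle Au_j,u_k\rangle^2\le C\mu^2. \tag{6.1}$$

**STEP 2: A trace identity.** Let $X_i$ be a smooth odd periodic function of $x_i$ that equals $x_i$ on $[-1,1]$. Put
$$P_i=\psi\,\partial_i,\qquad V_i=[X_i,H]=2\nabla X_i\cdot\nabla+\Delta X_i.$$
Then $[P_i,X_i]=\psi$ and $V_i^*=-V_i$, and $P_i^*+P_i$ is bounded. Define
$$\Theta(\mu)=\mu^{n+1}+\sum_A\|(1-E)AE\|_2^2,$$
where $A$ runs over the vector fields $P_i$ and $\nabla X_i$. Bounded terms contribute $O(\mu^n)$ to such squared norms. So $\|(1-E)AE\|_2^2\le C\Theta$ also for $A=P_i^*$ and $A=V_i$.

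Let $J=1$, or $J=\sigma$ in the symmetric case. Put
$$F=(\mu^2-H)E,\qquad N_J(\mu)=\operatorname{tr}(J\psi E),\qquad R_J(\mu)=\operatorname{tr}(J\psi F).$$
Note that $R_J'=2\mu N_J$ almost everywhere.

If $X_i$ commutes with $J$, cyclicity of the trace gives $R_J=\operatorname{tr}(JP_i[X_i,F])$. Now
$$[X_i,F]=-EV_iE+(1-E)X_iF-FX_i(1-E).$$
The last two terms have Hilbert–Schmidt norm at most $\|(1-E)V_iE\|_2$, because $\mu^2-\mu_j^2\le\mu_k^2-\mu_j^2$ when $\mu_j\le\mu<\mu_k$. In the trace they pair only with the off-diagonal blocks of $P_i$. Hence
$$R_J=S_i+O(\Theta),\qquad S_i=-\operatorname{tr}\big(J(EP_iE)(EV_iE)\big). \tag{6.2}$$
This holds for all $i$ if $J=1$, and for $i<n$ if $J=\sigma$.

For $J=\sigma$ and $i=n$, write $P=EP_nE$ and $V=EV_nE$. Since $P$ anticommutes with $\sigma$, we have $\operatorname{tr}(\sigma PV)=-\operatorname{tr}(\sigma VP)$. Transposition gives $\operatorname{tr}(\sigma PV)=\operatorname{tr}(\sigma VP)+O(\mu^{n+1})$. So $S_n=O(\mu^{n+1})$ in this case.

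On the other hand, $S_i=\sum_{\mu_j\le\mu}\langle V_iu_j,P_iJu_j\rangle+O(\Theta)$ for every $i$. Summing over $i$ and using the eigenvalue equation,
$$\sum_iS_i=2\sum_{\mu_j\le\mu}\int\psi\,g(\nabla u_j,\nabla Ju_j)+O(\Theta)=2(\mu^2N_J-R_J)+O(\Theta).$$
Comparing this with (6.2), we obtain
$$2\mu^2N_1=(n+2)R_1+O(\Theta),\qquad2\mu^2N_\sigma=(n+1)R_\sigma+O(\Theta). \tag{6.3}$$

**STEP 3: The bound $\Theta=O(\mu^{n+1})$.** Sum the first identity in (6.3) over a fixed partition of unity subordinate to translates of $Q$, and include the corresponding vector fields in $\Theta$. This gives
$$\mathcal N(\mu)=G(\mu)+O(\Theta(\mu)/\mu^2),\qquad G(\mu)=\frac{n+2}{2\mu^2}\operatorname{tr}F. \tag{6.4}$$
The bound $\mathcal N(\mu)\le C\mu^n$ implies $G'=O(\mu^{n-1})$.

Fix $\ell\ge1$. Let $L(s)$ be the largest number of $\mu_j$ in an interval of length $\ell$ contained in $(-\infty,s]$.

For $a\ge\ell$, a pair $(j,k)$ contributes to $\|(1-E_\mu)AE_\mu\|_2^2$ for a set of $\mu\in[a,a+\ell]$ of length at most $\min(\ell,\mu_k-\mu_j)$. Apply (6.1) with $\max(a,\mu_j)$ in place of $\mu$. We get
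$$\int_a^{a+\ell}\|(1-E_\mu)AE_\mu\|_2^2\,d\mu\le Ca^2\sum_{\mu_j\le a+\ell}\min\Big(1,\frac{\ell}{(a-\mu_j)_+^2}\Big)\le Ca^2L(a+\ell),$$
with $C$ independent of $\ell$. So the interval $(a,a+\ell)$ contains a point at which
$$\Theta(\mu)/\mu^2\le Ca^{n-1}+CL(a+\ell)/\ell.$$

Given an interval $[a,a+\ell]$ with $a\ge2\ell$, apply (6.4) at such a point in each of the two adjacent intervals. Intervals with $a<2\ell$ contain at most $C\ell^n$ of the $\mu_j$. It follows that
$$L(s)\le C_\ell s^{n-1}+\frac C\ell L(2s)\qquad(s\ge\ell).$$
Choose $\ell$ with $C/\ell\le2^{-n-1}$ and iterate. Since $L(s)\le Cs^n$, the last term tends to zero, and $L(s)\le Cs^{n-1}$. Now (6.1) gives
$$\Theta(\mu)\le\mu^{n+1}+C\mu^2\sum_{\mu_j\le\mu}\frac1{1+(\mu-\mu_j)^2}\le C\mu^{n+1}.$$

**STEP 4: Integration of (6.3).** The first identity now reads $(R_1/\mu^{n+2})'=O(\mu^{-2})$. So $R_1/\mu^{n+2}$ has a limit and differs from it by $O(1/\mu)$. By (6.3), $N_1=a\mu^n+O(\mu^{n-1})$ for some number $a$. The leading heat asymptotics $t^{n/2}\operatorname{tr}(\psi e^{-tH})\to(4\pi)^{-n/2}\int\psi$ show that $a=c_n\int\psi$.

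The second identity says that $G_\sigma=R_\sigma/\mu^{n+1}$ satisfies $G_\sigma'=O(1/\mu)$. Hence
$$|G_\sigma(\sqrt s\,\mu)-G_\sigma(\mu)|\le C|\log s|\qquad(s\ge\mu^{-2}).$$
Since $R_\sigma$ is bounded on $[0,1]$, it follows that
$$\operatorname{tr}(\sigma\psi e^{-H/\mu^2})=\mu^{-2}\int_0^\infty R_\sigma(\sqrt s\,\mu)e^{-s}\,ds=\mu^{n-1}\Big(G_\sigma(\mu)\int_{\mu^{-2}}^\infty s^{\frac{n+1}2}e^{-s}\,ds+O(1)\Big).$$

The heat kernel satisfies $p_t(x,y)\le Ct^{-n/2}e^{-c\operatorname{dist}(x,y)^2/t}$ for $t\le1$ [Ar]. Integrating $p_t(x,\sigma x)$ over $Q$ shows that the left side is $O(\mu^{n-1})$. Thus $G_\sigma=O(1)$, and (6.3) gives $N_\sigma=O(\mu^{n-1})$. ∎

*Proof of Theorem 4.2.* By scaling, assume $r=1$. Using an even cutoff, extend the metric from $\frac34Q$ to a $C$-metric on $\mathbb T$.

For a full cube, the model operator $H^0$ is the Laplacian of $\mathbb T$. For a half-cube, extend $\psi$ evenly, and let $H^0$ be the Neumann or Dirichlet Laplacian on $\{0<x_n<2\}$. Its spectral projections correspond to the even or odd parts $\frac12(1\pm\sigma)E_\mu$ on $\mathbb T$. In both cases, Proposition 6.1 gives the required estimate for $H^0$. In particular, its measure $\nu^0_\psi$ has mass $O((1+|s|)^{n-1})$ on $[s,s+1]$.

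Consider a wave for $H^0$ whose initial data are supported in $\frac12\overline Q$. By finite propagation speed, it stays in $\frac23Q$ for $|t|\le\tau=\tau(n,\Lambda)$. During this time it also solves the wave equation on $D$, with the same boundary condition. By uniqueness,
$$\psi^{1/2}\cos(t\sqrt H)\psi^{1/2}=\psi^{1/2}\cos(t\sqrt{H^0})\psi^{1/2}\qquad(|t|\le\tau).$$
Therefore $\rho_\tau*\nu_\psi=\rho_\tau*\nu_\psi^0\le C(1+|s|)^{n-1}$. Lemma 4.4, applied to both measures, shows that their masses on $[-\mu,\mu]$ differ by $O((1+\mu)^{n-1})$. ∎
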